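\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem*{question}{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\pa}{\par\medskip\noindent\refstepcounter{equation}\textbf{(\theequation)}\ }
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\An}{\mathrm{An}}
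\newcommand{\triv}{\mathrm{triv}}
\newcommand{\na}{\mathrm{na}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\ev}{ev}

\title{Local Contractibility of Analytic Spaces over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Berkovich analytic space over $\Z$, over the ring of integers of a number field, or over a countable Archimedean hybrid field has a basis of contractible open sets. The space need not be algebraic, smooth, or flat over the base. If it is compact, then it has the homotopy type of a finite complex, and it deformation retracts onto its non-Archimedean part. As an application of the method, we show that the non-Archimedean link of a Noetherian local ring with countable perfect residue field has finite homotopy type, including in mixed characteristic.
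\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cA$ be one of the following Banach rings:
\begin{enumerate}[label=(\alph*)]
\item the ring of integers $\O_F$ of a number field $F$, normed by the maximum of its Archimedean absolute values;
\item a countable subfield of $\C$, with the hybrid norm $\max\{|\cdot|_\infty,|\cdot|_0\}$.
\end{enumerate}
An \emph{analytic space} $X$ over $\cA$, in the sense of \cite{Ber90,LP}, is locally the zero set of finitely many analytic functions on an open subset of an affine space $\A^{n,\An}_{\cA}$. It comes with a map
$$
\lambda\colon X\to\M(\cA)
$$
to a star-shaped tree, whose centre is the trivial norm. We write $X^{\triv}$ for the central fibre. For $\cA=\Z$, the fibres of $\lambda$ are complex spaces modulo conjugation, Berkovich spaces over each $\Q_p$, and Berkovich spaces over the trivially valued fields $\mathbf F_p$ and $\Q$. Besides analytifications of schemes, the examples include the Schottky spaces and universal Mumford curves of \cite{PT}.

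Over a non-Archimedean field, local contractibility was proved by Berkovich for smooth spaces \cite{Ber99}, and by Hrushovski and Loeser for algebraic varieties \cite{HL}. Over $\cA$, Lemanissier and Poineau proved that all analytic spaces are locally path-connected \cite{LP}. Lemanissier and Stevenson proved that the affine line over $\cA$ is contractible, and that smooth projective curves are contractible in case (b) \cite{LS}. These results leave open the following basic question.

\begin{question}
Is every analytic space over $\cA$ locally contractible?
\end{question}

The first main result gives a positive answer. Recall that a \emph{Euclidean neighbourhood retract} (ENR) is a space homeomorphic to a retract of an open subset of some $\R^N$.

\begin{thmx}\label{thmA}
Let $X$ be an analytic space over $\cA$.
\begin{enumerate}
\item Every point of $X$ has a basis of contractible open neighbourhoods, and a basis of compact neighbourhoods that are ENRs.
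\item If $X$ is Hausdorff and second countable, then it has the homotopy type of a CW complex. If it is compact Hausdorff, then it has the homotopy type of a finite complex.
\end{enumerate}
\end{thmx}

More generally, every compact set defined by inequalities between absolute values of analytic functions is an ENR (Theorem \ref{semian}).

Following a remark of Berkovich \cite[Remark 2.5(ii)]{Ber09}, it is asked in \cite{LS} whether the inclusion of the central fibre into a hybrid analytification is a homotopy equivalence. Theorem \ref{thmA} lets us answer this for all compact analytic spaces over $\cA$.

\begin{thmx}\label{thmB}
Let $X$ be a compact Hausdorff analytic space over $\cA$.
\begin{enumerate}
\item If $\cA$ is a countable hybrid field, then $X^{\triv}$ is a strong deformation retract of $X$.
\item If $\cA=\O_F$, then $X$ strongly deformation retracts onto the preimage of a finite union of non-Archimedean branches of $\M(\cA)$.
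\end{enumerate}
\end{thmx}

The core of the proof is a statement about schemes over power series rings (Theorem \ref{formal}). It also applies to the \emph{non-Archimedean link}
$$
\Lk(R)=\{x\in\M(R,|\cdot|_0)\colon \max_{f\in\mathfrak m}|f(x)|=1/2\}
$$
of a Noetherian local ring $(R,\mathfrak m)$. For varieties, this space is an intrinsic substitute for the dual complex of a resolution \cite{Thu,Fan}.

\begin{thmx}\label{thmC}
Let $R$ be a Noetherian local ring that contains a field or has perfect residue field. If the residue field is countable, then $\Lk(R)$ is a compact ENR; in particular, it has the homotopy type of a finite complex.
\end{thmx}

Without countability these spaces are usually not metrizable, and the hybrid affine line over $\C$ is not even contractible \cite[Theorem A]{LS}. The last result is a weaker finiteness statement that holds in this generality.

\begin{thmx}\label{thmD}
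Let $K$ be a compact semianalytic subset of affine space over an arbitrary hybrid subfield of $\C$, or the link of a Noetherian local ring that contains a field or has perfect residue field. There is a map from $K$ to a finite complex that induces a bijection on homotopy classes of maps into every CW complex.
\end{thmx}

The proofs in \cite{Ber99,HL} construct deformations onto skeleta. We construct no such deformation. Instead, we show that enough compact subsets have the \emph{shape} of a finite complex, and deduce the ENR property by general topology. As in \cite{Ber99}, we use de Jong's alterations to fibre a scheme in semistable curves. To pass from power series to schemes, we adapt Gabber's partial algebraization \cite[Expos\'e V]{ILO}, which makes one variable algebraic at a time. In mixed characteristic this requires a possibly wild extension of the base, and the algebraization is not equivariant. A theorem of Floyd on finite quotients of ENRs, which needs no information on fixed points, removes this difficulty. The infinitely many branches near the centre are handled together by means of Eisenstein power series, and the Archimedean branches by o-minimality.

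\subsection{Organization}
In \S2, we collect the analytic and topological preliminaries. In \S3, we treat schemes over power series rings and prove Theorem \ref{thmC}. In \S4, we deduce that compact semianalytic sets are ENRs. Theorems \ref{thmA}, \ref{thmB} and \ref{thmD} are proved in \S5.

\section{Preliminaries}

\subsection{Analytifications and Analytic Spaces}

\pa All schemes are separated. Let $R$ be a Noetherian ring with the trivial norm, and let $X$ be an $R$-scheme of finite type. We write $X^{\An}$ for its analytification \cite[\S1]{Ber09}. If $X=\Spec B$, this is the space of multiplicative seminorms on $B$ that are at most $1$ on $R$.

Let $X^\beth\subseteq X^{\An}$ be the compact set of points $x$ such that $\Spec\H(x)\to X$ extends to the valuation ring $\H(x)^\circ$. The image of the closed point is then the \emph{centre} of $x$. We have $(\Spec B)^\beth=\M(B,|\cdot|_0)$, and $X^\beth=X^{\An}$ if $X$ is proper. A finite open cover of $X$ gives a closed cover of $X^\beth$, compatibly with intersections. A coherent ideal $I$ defines a continuous function $|I|\colon X^\beth\to[0,1]$, the maximum of the absolute values of generators at the centre.

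If $X$ is normal and integral and $X'\to X$ is finite and is the normalization in a normal field extension with automorphism group $G$, then $X^{\An}=X'^{\An}/G$. Indeed, $G$ is transitive on the geometric fibres.

\begin{lemma}\label{completion}
Let $J\subseteq R$ be an ideal, and let $R\to R'$ induce isomorphisms $R/J^m\simeq R'/J^mR'$ for all $m$. Then $(X_{R'})^{\An}\to X^{\An}$ is a homeomorphism above $\{|J|<1\}$.
\end{lemma}

\begin{proof}
Assume $X=\Spec B$. If $|J|(x)<1$, then $R\to\H(x)^\circ$ is $J$-adically continuous, so $x$ has a unique extension to $B\otimes_RR'$. The absolute value of an element of $B\otimes_RR'$ is a locally uniform limit of absolute values of elements of $B$. Hence the extension depends continuously on $x$.
\end{proof}

In particular, $\{|I|<1\}\subseteq X^\beth$ depends only on the formal completion of $X$ along $I$.

\pa An \emph{analytic function} on an open subset of $\A^{n,\An}_{\cA}$ is locally a uniform limit of rational functions without poles. Analytic spaces are glued from zero sets of such functions, by isomorphisms that preserve absolute values of functions \cite[Chapitre 2]{LP}. We use nothing else about them.

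\begin{definition}\label{defsemi}
A compact subset $K\subseteq\A^{n,\An}_{\cA}\times\R^l$ is \emph{semianalytic} if each point of $K$ has a neighbourhood in which $K$ coincides with
\begin{equation}\label{standard}
\{(x,p)\colon (|f_1(x)|,\dots,|f_m(x)|,p)\in P\},
\end{equation}
where the $f_j$ are analytic functions and $P\subseteq\R^m\times\R^l$ is a closed real semialgebraic set. A compact subset of $X^{\An}\times\R^l$ is \emph{semialgebraic} if the same holds with regular functions $f_j$ on an open subscheme of $X$.
\end{definition}

A \emph{box} is a compact set defined by finitely many conditions $a\le|f|\le b$ and $a\le p_i\le b$, with $f$ a polynomial or a regular function. Every point has a basis of neighbourhoods that are boxes.

\subsection{Neighbourhood Retracts and Shape}

\pa A \emph{compactum} will mean a compact metrizable space of finite dimension. A \emph{dendrite} is a contractible, locally connected compactum of dimension at most one; it is an ENR. If $E\subseteq K'$ is closed and $E\to Z$ is a map of compacta, then the adjunction space $K'\cup_EZ$ is a compactum. We write $W^+$ for the one-point compactification of $W$. We use the following standard facts \cite{Bor,Hu}.
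\begin{itemize}
\item A compactum is an ENR if and only if it is locally $n$-connected for all $n$.
\item The inclusion of a closed ENR in an ENR is a cofibration.
\item If $K'$, $E$ and $Z$ are compact ENRs, then so is $K'\cup_EZ$.
\item A metrizable space that is locally an ENR is an absolute neighbourhood retract, and has the homotopy type of a CW complex.
\end{itemize}
A compact ENR has the homotopy type of a finite complex \cite{West}.

\begin{theorem}[Floyd \cite{Flo51,Flo55}]\label{floyd}
If a finite group $G$ acts on a compact ENR $K$, then $K/G$ is an ENR.
\end{theorem}

If moreover $K$ is contractible and $G$ has a fixed point, then $K/G$ is simply connected and acyclic \cite[II.6.3, III.7.12]{Bre}, hence contractible. This applies to any action on a dendrite, since the convex hull of an orbit is a finite tree and so contains a fixed point.

\pa A map of compacta is a \emph{shape equivalence} if it induces a weak equivalence on $\Map(-,T)$ for every CW complex $T$. A compactum $K$ has \emph{finite} (resp.\ \emph{trivial}) \emph{shape} if it admits a shape equivalence to a finite complex (resp.\ a point). Equivalently, the functor $\Map(K,-)$ on homotopy types is corepresented by a finite complex (resp.\ a point). A compact ENR has finite shape, and it has trivial shape exactly when it is contractible.

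\begin{lemma}\label{shape}
The following hold for compacta.
\begin{enumerate}[label=(\roman*)]
\item A map with contractible fibres is a shape equivalence.
\item If $K'$, $E$ and $Z$ have finite (resp.\ trivial) shape, then so does $K'\cup_EZ$.
\item If $s\colon K\to[0,1]$ is continuous and $K$ deformation retracts onto $\{s\le s'\}$ for all $s'>0$, then $\{s=0\}\hookrightarrow K$ is a shape equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\Map(K,T)$ is the space of sections of the constant sheaf $T$ on $K$ \cite[\S7.1]{HTT}. On a compactum, equivalences of sheaves are detected on stalks \cite[7.2.1.12, 7.2.3.6]{HTT}. By proper base change, the stalk of $f_*T$ at $y$ is $\Map(f^{-1}(y),T)$ \cite[7.3.1.18]{HTT}. This gives (i) and (iii). It also shows that the constant sheaf on $K'\cup_EZ$ is the homotopy fibre product of the direct images from $K'$ and $Z$ over the direct image from $E$. Thus $\Map(K'\cup_EZ,-)$ is corepresented by a homotopy pushout of finite complexes (resp.\ of points).
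\end{proof}

The next criterion is of a classical kind. We include a proof.

\begin{proposition}\label{criterion}
If every point of a compactum $K$ has a basis of compact neighbourhoods of finite shape, then $K$ is an ENR.
\end{proposition}

\begin{proof}
Embed $K$ in $\R^N$, and write $L(\eta)$ for the open $\eta$-neighbourhood of a subset $L$. We first show:
\begin{itemize}
\item[($*$)] For each $\eps>0$ there is $\delta>0$ with the following property. For each $\eta>0$ there is $\eta'>0$ such that any map from a sphere to $K(\eta')$ of diameter $<\delta$ extends to a map from the ball to $K(\eta)$ of diameter $<\eps$.
\end{itemize}
Given $x\in K$, choose a compact neighbourhood $L$ of diameter $<\eps/2$ with a shape equivalence $L\to Q$ to a finite complex. This map is null-homotopic on a smaller compact neighbourhood $L'$. For $\eta<\eps/4$, the inclusion $L\to L(\eta)$ factors through $Q$ up to homotopy, so $L'\to L(\eta)$ is null-homotopic. By Tietze's theorem, so is $L'(\eta')\to L(\eta)$ for small $\eta'$. Cover $K$ by the interiors of finitely many $L'$, and let $3\delta$ be a Lebesgue number. For $\eta'<\delta$, a subset of $K(\eta')$ of diameter $<\delta$ lies in some $L'(\eta')$. This proves ($*$).

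Fix $n$. By induction on skeleta, ($*$) gives for each $\eps$ a number $\delta'(\eps)\le\eps$ with the following property. Let $T$ be a finite complex of dimension $\le n$, let $T'$ be a subcomplex containing all vertices, and let $g\colon T'\to K$ send $\sigma\cap T'$ to a set of diameter $<\delta'(\eps)$ for each simplex $\sigma$. Then, for every $\eta>0$, the map $g$ extends to a map $T\to K(\eta)$ sending simplices to sets of diameter $<\eps$.

Put $\delta_i=\delta'(2^{-i}\eps)$. By ($*$), a map $S^{n-1}\to K$ of diameter $<\delta$ extends to a map $g_0\colon B^n\to K(\delta_0/3)$ of diameter $<\eps$. Given an extension $g_i\colon B^n\to K(\delta_i/3)$, triangulate $B^n$ so that the images of simplices have diameter $<\delta_i/3$. Keep $g_i$ on the boundary, and move the images of the other vertices to nearest points of $K$. The result extends to $g_{i+1}\colon B^n\to K(\delta_{i+1}/3)$, at distance less than $2^{1-i}\eps$ from $g_i$. The $g_i$ converge uniformly to an extension $B^n\to K$ of diameter at most $9\eps$. So $K$ is locally $n$-connected for all $n$.
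\end{proof}

\subsection{Tame Compacta}

To obtain contractible neighbourhoods, we carry one more property through the induction.

\begin{definition}
A compactum $K$ with a continuous function $\phi\colon K\to\R$ is \emph{tame} if
\begin{enumerate}[label=(\alph*)]
\item $\phi^{-1}([a,b])$ is a (possibly empty) ENR for all $a\le b$;
\item $K^\eps:=\{0<\phi\le\eps\}^+$ is contractible for all small $\eps>0$.
\end{enumerate}
For a space mapping to $\R^l$, the function $\phi$ is always the last coordinate (and $\phi=0$ if $l=0$).
\end{definition}

By (a), both $K$ and $K^\eps$ are ENRs.

\begin{lemma}\label{tame}
Assume that all maps below commute with $\phi$.
\begin{enumerate}[label=(\roman*)]
\item If $K'$, $E$ and $Z$ are tame, then so is $K'\cup_EZ$. In particular, $K$ is tame if it has a finite closed cover whose members and their intersections are all tame.
\item Retracts of tame compacta, and quotients by finite groups, are tame.
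\item The product of a dendrite and a compact semialgebraic subset of $\R^l$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the space $(K'\cup_EZ)^\eps$ is a pushout of contractible spaces along a cofibration. The case of retracts is clear. For quotients, use Theorem \ref{floyd} and the fixed point at infinity in $K^\eps$. For (iii), use semialgebraic triangulation and triviality \cite[Chapters 8--9]{vdD}: for small $\eps$, the set $\{0<\phi\le\eps\}$ is a product $W\times(0,\eps]$, and $(W\times(0,\eps])^+=W^+\wedge[0,\eps]$ is contractible.
\end{proof}

\section{Schemes over a formal polydisc}

\subsection{The Statement}

\pa Let $\Lambda$ be a ring of one of three types:
\begin{enumerate}[label=(\Roman*)]
\item a countable field;
\item a complete discrete valuation ring of mixed characteristic, with uniformizer $\varpi$ and countable perfect residue field;
\item the ring of integers of a number field.
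\end{enumerate}
Let $A=\Lambda[[y_1,\dots,y_n]]$, with the trivial norm. This ring is excellent \cite{KS}. Put $J=(\varpi,y)$ in type (II) and $J=(y)$ otherwise. For an $A$-scheme $X$ of finite type, set
$$
X^\circ=\{x\in X^{\An}\colon |J|(x)<1\}.
$$

\pa Compact subsets of $X^\circ$ are compacta. They are metrizable because $A$ has a countable $J$-adically dense subring. For the dimension, it suffices to bound that of $\M(B,|\cdot|_0)$ for $B$ Noetherian of dimension $d$. By Abhyankar's inequality, the value group of each point has rational rank at most $d$. So the image of any map $(|f_1|,\dots,|f_m|)$ lies in a countable union of sets that are, in logarithmic coordinates on a coordinate stratum, rational subspaces of dimension $\le d$. This image has dimension $\le d$ by the countable sum theorem, and $\M(B,|\cdot|_0)$ is the inverse limit of such images.

We call $X$ \emph{tame} if all compact semialgebraic subsets of $X^\circ\times\R^l$ are tame.

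\begin{theorem}\label{formal}
Every $A$-scheme of finite type is tame.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{completion}, we may assume that $R$ is complete. By Cohen's theorem, $R$ is a quotient of a ring $A$ of type (I) or (II). Then $\Lk(R)$ is the compact semialgebraic subset $\{|J|=1/2\}$ of $(\Spec R)^\circ$.
\end{proof}

\pa Let $Y$ be affine. A subset of $Y^\circ\times\R^l$ is \emph{basic} if it is the whole subset \eqref{standard} of $Y^{\An}\times\R^l$, where $P$ is compact and the $f_j$ generate the $A$-algebra $\O(Y)$. We always omit the $f_j$ that are zero. By intersecting with boxes, any compact semialgebraic set is a finite union of basic subsets of affine opens, and their intersections are again basic. By Lemma \ref{tame}(i), it suffices to treat basic sets.

\subsection{Semistable Curves}

\pa\label{curve} Let $S$ be a normal integral scheme, proper over $A$. Let $\pi\colon\cC\to S$ be a proper semistable curve with smooth, geometrically connected generic fibre. Let $D$ be a closed subscheme of $\cC$ that lies in the smooth locus and is \'etale over $S$. Let $f_1,\dots,f_m$ be nonzero rational functions that define morphisms $\cC\to\P^1$, and whose zeros and poles on the generic fibre lie in $D$.

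Let $\Sigma$ be the disjoint union of $D$ and the singular subscheme of $\pi$, the latter being defined by the first Fitting ideal of $\Omega_{\cC/S}$. Put $h=|I_\Sigma|\colon\cC^{\An}\to[0,1]$.

\begin{definition}
Let $U$ be an affine $S$-scheme. A \emph{chart} over $U$ is an \'etale $\cC_U$-scheme $V$ of finite type, with nonempty geometrically connected fibres over $U$, together with functions $u,w$ of one of three kinds:
\begin{itemize}
\item \emph{nodal}: $uw=a\in\O(U)$, and $V\to\Spec\O(U)[u,w]/(uw-a)$ is \'etale and is an isomorphism above $\{u=w=0\}$;
\item \emph{marked}: $w=0$, and $u\colon V\to\A^1_U$ is \'etale and is an isomorphism above $\{u=0\}$;
\item \emph{plain}: $u=w=1$.
\end{itemize}
We require that the preimage $\Sigma_V$ of $\Sigma$ be $\{u=w=0\}$. We also require that, for each $j$, either $f_j$ or $1/f_j$ be a unit times $gu^\nu w^\mu$, with $g\in\O(U)$ and $\nu,\mu\ge0$. An \emph{atlas} is a finite family of charts that covers $\cC_U$ and for which $\bigsqcup\Sigma_V\to\Sigma_U$ is an isomorphism.
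\end{definition}

A singular geometric fibre of a nodal chart is connected and has one node, so it consists of two components, $\{u=0\}$ and $\{w=0\}$. Hence, in every chart, each of $V[1/u]$ and $V[1/w]$ is either empty or smooth over $U$ with nonempty geometrically connected fibres.

\begin{lemma}\label{atlas}
After replacing $S$ by its normalization in any sufficiently large finite extension of its function field, atlases exist Zariski-locally on $S$.
\end{lemma}

\begin{proof}
An \'etale cover of a normal scheme becomes a Zariski cover after such a replacement. By spreading out, it therefore suffices to find an atlas over $U=\Spec\O$, where $\O$ is a strict henselization of $S$. By properness, the charts need only cover the closed fibre. The scheme $\Sigma_U$ is finite over $U$, so it is a disjoint union of strictly henselian local schemes. We use one chart for each of them, and plain charts elsewhere.

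Let $c$ be a closed point of the closed fibre. The local structure of nodal curves \cite[Tag 0CBY]{Stacks} gives an \'etale neighbourhood $V$ of $c$, with functions $u,w$ defining an \'etale map of the appropriate kind. If $c\in\Sigma$, remove all components of $\Sigma_V$ except the local one through $c$; this gives the required isomorphisms. Shrink $V$ so that $f_j$ or $1/f_j$ is regular, for each $j$. Choose a section of $V\to U$ that meets an irreducible component of the closed fibre containing $c$. Replace $V$ by the union of the connected components of the fibres that meet this section. This union is open \cite[15.6.5]{EGA} and contains $c$, so it contains $\Sigma_V$.

It remains to factor a regular function $f=f_j^{\pm1}$. Suppose first that $V$ is smooth over $U$ and that $f$ is invertible on the generic fibre. If $g$ is the pullback of $f$ by a section, then $f/g$ is a unit. Indeed, by normality this can be checked over the codimension one points of $U$, where the special fibre is an integral principal divisor. This settles plain charts, and also marked charts after dividing by a power of $u$.

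In a nodal chart, we obtain $g_1,g_2\in\O$ such that $f/g_1$ is a unit on $V[1/u]$ and $f/g_2$ is a unit on $V[1/w]$. Let $\nu\in\Z$ be the order at the node of the restriction of $f/g_1$ to the closed fibre of $V[1/u]$. Consider any discrete valuation ring of $\Frac\O$ that dominates $\O$. Over its completion, the formal fibre of the node is the annulus $|a|<|u|<1$, and $f$ is invertible there. By the slope formula, $|f|=|g_1||u|^\nu$ on this annulus. Letting $|u|$ tend to $|a|$ gives $|g_2|=|g_1a^\nu|$.

A normal Noetherian local domain is the intersection of the discrete valuation rings of its fraction field that dominate it. So $g_2/(g_1a^\nu)$ is a unit of $\O$. Thus $f/(g_1u^\nu)$ is a unit outside $\Sigma_V$, which has codimension at least two in the normal scheme $V$, and so it is a unit on $V$. If $\nu<0$, this says that $f$ is a unit times $g_2w^{-\nu}$.
\end{proof}

\pa Let $K'\subseteq\cC^{\An}\times\R^l$ be the set \eqref{standard} for a compact $P$, and assume that it lies in $\cC^\circ\times\R^l$. Let $K'\to B$ be the quotient map that collapses each connected component of each fibre of
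$$
K'\to S^{\An}\times[0,1]\times\R^l,\qquad (x,p)\mapsto(\pi(x),h(x),p).
$$
By the monotone-light factorization theorem \cite[VIII.4]{Why}, the space $B$ is compact and metrizable. It plays the role of the relative skeleton of \cite{Ber99}. Its definition involves no choices, so automorphisms of the data act on it.

\begin{proposition}\label{skeleton}
Suppose that $S$ is tame and that atlases exist Zariski-locally on $S$. Then $B$ is tame, and the fibres of $K'\to B$ are dendrites.
\end{proposition}

\begin{proof}
By Lemma \ref{tame}(i), we may restrict everything to the part above $U^\beth$, where $U\subseteq S$ is an affine open with an atlas. Let $O_1,\dots,O_r$ be the images in $\cC_U$ of the nonempty schemes $V[1/u]$ and $V[1/w]$. They form an open cover of $\cC_U\setminus\Sigma$, and they have nonempty geometrically connected fibres.

Fix $s\in U^\beth\cap S^\circ$. Call a connected component of a fibre of $h$ on $\pi^{-1}(s)$ a \emph{cell}. There are two cases.
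\begin{itemize}
\item By Lemma \ref{completion}, the locus $\{h<1\}$ is the disjoint union of the same loci in the model curves $\{uw=a\}$ and $\A^1$. So the cells with $h<1$ are the sets $\{|u|=\alpha,\ |w|=\beta\}$ in the charts. Each is a point or a set $\{|T|=\gamma\}$ in the affine line over $\H(s)$.
\item The locus $\{h=1\}$ is the generic fibre of the formal completion of the smooth curve $(\cC\setminus\Sigma)\otimes\H(s)^\circ$. Its cells correspond to the connected components of the special fibre. Each $O_i$ meets exactly one component, in a dense open subset.
\end{itemize}
All these cells are contractible, locally connected and of dimension at most one, by \cite[Chapter 4]{Ber90} and \cite[Theorem 5.2]{Ber99}. So they are dendrites. The monomial form of $f_j$ shows that $|f_j|$ is constant on each cell of the first kind. It is also constant on each $O_i^\beth\cap\pi^{-1}(s)$, hence on each cell of the second kind. Therefore the fibres of $K'\to B$ are cells.

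For a chart $V$, let $K'_V$ be the preimage of $K'$ in $V^\beth\times\R^l$. Let $E_V\subseteq U^\beth\times[0,1]^2\times\R^l$ be its image under $(\pi,|u|,|w|,p)$. In coordinates $(s,\alpha,\beta,p)$, the set $E_V$ is defined by $\alpha\beta=|a(s)|$, by $\beta=0$, or by $\alpha=\beta=1$, according to the kind of $V$, together with the condition obtained by substituting $(|g(s)|\alpha^\nu\beta^\mu)^{\pm1}$ for the $|f_j|$ in \eqref{standard}. So $E_V$ is semialgebraic, hence tame. The fibres of $K'_V\to E_V$ are connected, so $K'_V\to B$ factors through a continuous map $E_V\to B$.

Let $B^1=B\cap\{h=1\}$. The description of the cells shows that $B$ is obtained by attaching $\bigsqcup E_V$ to $B^1$ along the tame subset $\{\max(\alpha,\beta)=1\}$. It remains to see that $B^1$ is tame. It is covered by the images $B_i$ of $K'\cap(O_i^\beth\times\R^l)$. Each $B_i$ projects homeomorphically onto a semialgebraic subset of $U^\beth\times\R^l$, namely a copy of $E_V\cap\{\alpha=1\}$ or $E_V\cap\{\beta=1\}$. An intersection $B_{i_1}\cap\dots\cap B_{i_k}$ is the part of $B_{i_1}$ above $W^\beth$, where $W$ is the open set $\pi(O_{i_1}\cap\dots\cap O_{i_k})$. This is again semialgebraic, and Lemma \ref{tame}(i) applies.
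\end{proof}

\subsection{Reduction to Relative Dimension Zero}

For an integral $A$-scheme $X$ of finite type, let $T$ be the closure of its image in $\Spec A$, and let $e(X)$ be the transcendence degree of its function field $\kappa(X)$ over $\kappa(T)$.

\begin{proposition}\label{reduction}
Suppose that every basic set contained in $Y^\beth\times\R^l$ is tame, for every normal integral affine $A$-scheme $Y$ of finite type with $e(Y)=0$. Then every $A$-scheme of finite type is tame.
\end{proposition}

\begin{proof}
Put $d(X)=\dim T+e(X)$, and take the maximum over the components if $X$ is reducible. By the dimension inequality, $d$ decreases on proper closed subschemes of an integral scheme. We argue by induction on $d$. By Lemma \ref{tame}(i), it suffices to treat a basic set $K$ for an integral affine scheme $Y$.

\smallskip\noindent\emph{Case 1: $e(Y)=0$.} Cut $K$ into pieces by imposing $|f_j|\le1$ or $|f_j|\ge1$ for each $j$, and replace $f_j$ by $1/f_j$ in the second case. The pieces and their intersections are basic sets for the spectra of the subrings of $\kappa(Y)$ generated by the new functions. So we may assume that $K\subseteq Y^\beth\times\R^l$. The preimage $K'$ of $K$ in the normalization is tame by hypothesis. The normalization is an isomorphism outside a proper closed subscheme $Z$. Hence $K=K'\cup_EK_Z$, where $E$ and $K_Z$ are the parts of $K'$ and $K$ above $Z$. These are tame by induction.

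\smallskip\noindent\emph{Case 2: $e(Y)\ge1$.} Embed $Y$ by the $f_j$, and let $X$ be its closure in $(\P^1_A)^m$. Choose a subfield $L_0$ that contains $\kappa(T)$, is algebraically closed in $\kappa(X)$, and over which $\kappa(X)$ has transcendence degree one. For a large finite normal extension $L/L_0$, the compositum $L\cdot\kappa(X)$ is the function field of a smooth projective geometrically connected curve over $L$, on which the zeros and poles of the $f_j$ are rational.

We apply the equivariant semistable alteration theorem to this marked curve; see \cite[Theorem 2.4]{dJ} or \cite[Theorem 1.5 and Corollary 1.6]{Tem}. After enlarging $L$, it gives data $\cC\to S$ and $D$ as in (\ref{curve}), with $\kappa(S)=L$ and $\kappa(\cC)=L\cdot\kappa(X)$, an action of $G=\operatorname{Aut}(L/L_0)$ on these data, and a $G$-invariant morphism $\cC\to X$. Enlarging $L$ again, we may assume that atlases exist Zariski-locally. The scheme $S$ is tame, since $d(S)=d(X)-1$.

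Let $K'$ be the preimage of $K$ in $\cC^{\An}\times\R^l$. By Proposition \ref{skeleton} and Lemma \ref{tame}(ii), the space $B/G$ is tame. The fibres of $K'/G\to B/G$ are quotients of dendrites by finite groups, so they are contractible. By Lemma \ref{shape}(i), the space $K'/G$ has finite shape, and $(K'/G)^\eps$ has trivial shape for small $\eps$.

The map $\cC^{\An}/G\to X^{\An}$ is bijective outside a proper closed subscheme $Z$ of $X$. With $E$ and $K_Z$ as in Case 1, we get
$$
K=(K'/G)\cup_{E/G}K_Z,
$$
where $E/G$ and $K_Z$ are tame by induction and Lemma \ref{tame}(ii). By Lemma \ref{shape}(ii), the set $K$ has finite shape, and $K^\eps$ has trivial shape for small $\eps$.

This holds for all basic sets for $Y$, and every point of a basic set has a basis of basic neighbourhoods in it. By Proposition \ref{criterion}, all basic sets for $Y$ are ENRs. It follows that $K^\eps$ is an ENR of trivial shape, so $K$ is tame.
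\end{proof}

\subsection{Partial Algebraization}

\pa Put $\cE_n=A$ in types (I) and (II). In type (III), let
$$
\cE_n=\bigcup_{M\ge1}\Lambda[[y_1/M,\dots,y_n/M]][1/M]
$$
be the ring of \emph{Eisenstein series}. Write $y'=(y_1,\dots,y_{n-1})$. We call $f\in\cE_n$ \emph{regular of order $d$} if $f(0,y_n)$, reduced modulo $\varpi$ in type (II), has order $d<\infty$. A nonzero series, not divisible by $\varpi$ in type (II), becomes regular after a substitution $y_i\mapsto y_i+y_n^{e_i}$ for $i<n$. Such substitutions preserve $A$, $J$ and $\cE_n$.

\begin{lemma}\label{weierstrass}
The ring $\cE_n$ is local, Noetherian and henselian. If $f$ is regular of order $d$, then $f$ is a unit times a Weierstrass polynomial in $\cE_{n-1}[y_n]$, and $\cE_n/(f)$ is free over $\cE_{n-1}$ with basis $1,\dots,y_n^{d-1}$.
\end{lemma}

\begin{proof}
Only type (III) needs an argument. Let $g\in\cE_n$, and put $z_n=y_n/N$ and $z'=y'/N'$. Choose $N$, and then $N'$, sufficiently divisible. After multiplication by nonzero scalars, $f$ and $g$ lie in $\Lambda[[z]]$, and $f$ is a unit times $z_n^d$ modulo $z'$. Formal Weierstrass division in $\Lambda[[z']][[z_n]]\subseteq\cE_n$ then divides $g$ by $f$. The division is unique, as it is so in $(\Frac\Lambda)[[y]]$. All the assertions follow from this division theorem, exactly as for convergent power series.
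\end{proof}

\pa\label{tools} We use four results from commutative algebra.
\begin{enumerate}[label=(\alph*)]
\item (Epp \cite{Epp}, \cite[Tag 09F9]{Stacks}.) Let $\Lambda\subseteq W$ be an extension of discrete valuation rings, with $\Lambda$ of type (II) and residue fields $k\subseteq k_W$. If $\bigcap_i k_W^{p^i}$ is algebraic over $k$, then all ramification indices become $1$ after a finite extension of $\Lambda$ and normalization. As $k$ is perfect, this persists under further finite extensions.
\item (Cohen--Gabber \cite[Expos\'e IV, 2.1.1]{ILO}.) A reduced, equidimensional, complete Noetherian local ring containing a field is finite and generically \'etale over a power series ring over a coefficient field.
\item (Elkik \cite[Th\'eor\`eme 5]{Elk}.) If a Noetherian ring $H$ is henselian along $\Delta\in H$, with $\Delta$-adic completion $\widehat H$, then $H[1/\Delta]$ and $\widehat H[1/\Delta]$ have the same finite \'etale covers.
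\item (Formal gluing \cite[Tag 05ES]{Stacks}.) If $H\to H'$ is flat and $H/\Delta\simeq H'/\Delta$, then an $H$-module is the same as an $H'$-module and an $H[1/\Delta]$-module, identified over $H'[1/\Delta]$. This is compatible with tensor products.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{formal}]
We treat the types (I), (II), (III) in this order. Within each type, we argue by induction on $n$, for all $\Lambda$ at once. By Proposition \ref{reduction}, we may take a normal integral affine scheme $Y$ with $e(Y)=0$, and a basic set $K\subseteq Y^\beth\times\R^l$ defined by $f_1,\dots,f_m$.

Let $n=0$. Then $Y$ is the spectrum of a field, or an open subscheme of the spectrum of a Dedekind ring finite over $\Lambda$. So $Y^\beth$ is a star-shaped dendrite, or a point. Each branch is parametrized by the absolute value of a uniformizer, and the $|f_j|$ are monomials in this parameter. They equal $1$ on all but finitely many branches. Thus $K$ is tame by Lemma \ref{tame}(i) and (iii). From now on, let $n\ge1$.

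\smallskip\noindent\emph{Step 1: choice of coordinates.} We reduce to the case where there is a nonzero $\delta\in A$, not divisible by $\varpi$ in type (II), with the following property.
\begin{itemize}
\item[($\dagger$)] The scheme $Y[1/\delta]$ is open in a finite \'etale $A[1/\delta]$-scheme $Y'$. In types (I) and (III), it equals $Y'$, and the $f_j$ are units on it. In type (II), its complement and the zero sets of the $f_j$ in it are unions of connected components of $Y'\cap\{\varpi=0\}$.
\end{itemize}
If $\varpi$ vanishes on $Y$, then the theorem follows from type (I). Otherwise, if $Y\to\Spec A$ is not dominant, take $\delta$ vanishing on $Y$ and $Y'=\emptyset$.

Suppose that it is dominant, and let $A'\subseteq\O(Y)$ be the normalization of $A$ in $\kappa(Y)$. In type (III), the extension is generically \'etale, so ($\dagger$) holds. In the other types, $A'$ is a complete local domain, and $Y^{\An}$ and $Y^\circ$ depend only on $Y\to\Spec A'$. So we may replace $A$ by any power series ring of the same type over which $A'$ is finite. In type (I), we get ($\dagger$) from (\ref{tools})(b).

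In type (II), apply (\ref{tools})(a) to the localizations of $A'$ at the minimal primes over $\varpi$. Its hypothesis holds because their residue fields are fraction fields of complete local domains with residue field finite over $k$. We may take the extension of $\Lambda$ to be Galois. Replace $\Lambda$ by this extension, and $Y$ by its normalization in a compositum. This is permitted by Lemma \ref{tame}(ii), since $K$ is the quotient of its preimage by a finite group.

Now $A'/\varpi$ is generically reduced, hence reduced because $A'$ is normal. It is equidimensional of dimension $n$. Lifting the parameters given by (\ref{tools})(b), we get a finite injection $\Lambda[[z_1,\dots,z_n]]\to A'$ that is \'etale above the prime $(\varpi)$. Take its source as the new $A$. Over the discrete valuation ring $A_{(\varpi)}$, the scheme $Y$ is open in the semilocal Dedekind scheme defined by $A'$. Spreading this out gives ($\dagger$).

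\smallskip\noindent\emph{Step 2: descent to a henselization.} After a change of coordinates and multiplication by $y_n$, the series $\delta$ is regular of positive order. So it is a unit of $\cE_n$ times a Weierstrass polynomial $\Delta\in\cE_{n-1}[y_n]$. Let $H$ be the henselization of $\cE_{n-1}[y_n]$ at the origin of the closed fibre. It maps to $\cE_n$, and Lemma \ref{weierstrass} gives
$$
H/\Delta^i=\cE_{n-1}[y_n]/\Delta^i=\cE_n/\Delta^i\qquad(i\ge1).
$$
Thus $H$ and $\cE_n$ have the same $\Delta$-adic completion, and $H\to\cE_n$ is faithfully flat.

By (\ref{tools})(c), applied to both rings, the cover $Y'\otimes_A\cE_n$ descends to $H[1/\Delta]$. In type (II), the same result modulo $\varpi$ shows that the connected components of $\{\varpi=0\}$ descend. By ($\dagger$), the scheme $Y[1/\delta]$ is the complement of some of these components, and each ideal $(f_j)$ on it is a product of their ideals. So in all types the affine scheme $Y\otimes_A\cE_n[1/\Delta]$ and its ideals $(f_j)$ descend to $H[1/\Delta]$.

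By (\ref{tools})(d), there are an affine $H$-scheme $Y_H$ and ideals $I_j\subseteq\O(Y_H)$ whose base changes to $\cE_n$ are $Y\otimes_A\cE_n$ and $(f_j)$. The scheme $Y_H$ is of finite type, by faithful flatness. As $I_j/\Delta I_j=(f_j)/(\Delta f_j)$, we can choose $f'_j\in I_j$ with
\begin{equation}\label{approx}
f'_j=f_j(1+\Delta g_j),\qquad g_j\in\O(Y)\otimes_A\cE_n.
\end{equation}

\smallskip\noindent\emph{Step 3: comparison of the analytifications.} The scheme $Y_H$ and the $f'_j$ come from a scheme $Y_1$ of finite type over an \'etale $\cE_{n-1}[y_n]$-algebra $H_1$. Since $H_1$ is \'etale, $Y\otimes_A\cE_n=Y_1\otimes_{H_1}\cE_n$ is open in $Y_1\otimes_{\cE_{n-1}[y_n]}\cE_n$.

All of this is defined at a finite level $M$, where $M=1$ in types (I) and (II). That is, with $z=y/M$ and $R=\Lambda[[z_1,\dots,z_{n-1}]]$, we may regard $Y_1$ as an $R[z_n]$-scheme of finite type, with an open immersion
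$$
Y\otimes_A\Lambda[[z]][1/M]\hookrightarrow Y_1\otimes_{R[z_n]}\Lambda[[z]]
$$
on whose source \eqref{approx} holds. Apply Lemma \ref{completion} to $A[z]\to\Lambda[[z]]$ and to $R[z_n]\to\Lambda[[z]]$. It identifies $\{x\in Y^\circ\colon \max_i|y_i(x)|<|M(x)|\}$ with an open subset of $Y_1^\circ$, where $Y_1$ is viewed as an $R$-scheme. By induction on $n$, the $R$-scheme $Y_1$ is tame.

On the compact set $K\cap\{|M|=1\}$ we have $|y_i|<|M|$, $|\Delta|<1$ and $|g_j|\le1$, the last because $K\subseteq Y^\beth\times\R^l$. So, for some $c<1$, the inequalities $|y_i|<|M|$ and $|\Delta g_j|<1$ hold on a neighbourhood of $K\cap\{|M|\ge c\}$. There $|f'_j|=|f_j|$. Hence $K\cap\{|M|\ge c\}$ is a compact semialgebraic subset of $Y_1^\circ\times\R^l$, and it is tame.

This finishes types (I) and (II). In type (III), the sets $K\cap\{|M|\le c\}$ and $K\cap\{|M|=c\}$ lie in the disjoint union of the open sets $\{|\mathfrak p|<1\}$, for the finitely many primes $\mathfrak p\mid M$. By Lemma \ref{completion} for $A\to\widehat\Lambda_{\mathfrak p}[[y]]$, they are tame by type (II). We conclude by Lemma \ref{tame}(i).
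\end{proof}

\section{Semianalytic sets}

\subsection{The Statement}

\pa In this section and in \S\ref{extension}, we also allow $\cA$ to be a countable field with the trivial norm. Let $\Lambda$ be the ring underlying $\cA$; it is of type (I) or (III). For a space $K$ over $\M(\cA)$, let $K^{\na}=K\cap\{|2|\le1\}$ be its non-Archimedean part. For an Archimedean branch $\{|\sigma(\cdot)|_\infty^s\colon 0\le s\le1\}$ of $\M(\cA)$, let $K^\sigma$ be the part of $K$ above it.

\begin{theorem}\label{semian}
If $K\subseteq\A^{n,\An}_{\cA}\times\R^l$ is compact and semianalytic, then $K$, $K^{\na}$, $K^{\triv}$ and the $K^\sigma$ are tame.
\end{theorem}

The set $K^{\triv}$ is semianalytic over the trivially normed field $\Frac\Lambda$, so it is covered by the assertion for $K^{\na}$ over that field. The sets $K^{\na}$ and $K^\sigma$ form a finite closed cover of $K$, and any two of them meet in $K^{\triv}$. So it suffices to treat $K^{\na}$ and $K^\sigma$.

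\pa We first add a coordinate $t$, in order to avoid trivially valued points. Let $\widetilde K$ be the part of the preimage of $K$ in $\A^{n+1,\An}_{\cA}\times\R^l$ where $|t|=1/2$. It is compact and semianalytic, and it surjects onto $K$. Write $T$ for the list of all $n+1$ coordinates.

\begin{lemma}\label{tube}
Let $V$ be a neighbourhood of a point $x\in\A^{n+1,\An}_{\cA}$ with $|t(x)|=1/2$. There are $q\in\Lambda[T]$ with $q(x)\ne0$, and rational functions $g_1=t,g_2,\dots,g_r$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda[g_1,\dots,g_r][1/t]=\Lambda[T][1/(tq)]$, and $|g_i(x)|<1$ for all $i$;
\item every point at which $q\ne0$, $|t|=1/2$ and all $|g_i|\le1$ lies in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V$ is defined by finitely many conditions $|f|<\rho$ or $|f|>\rho$, with $f\in\Lambda[T]$ and $\rho>0$. For each of them, choose integers $a$ and $b>0$ such that $2^{-a/b}$ lies strictly between $|f(x)|$ and $\rho$. Take the function $f^b/t^a$ in the first case, and $t^a/f^b$ in the second. Add $t$ and the functions $t^NT_i$ for large $N$. Let $q$ be the product of the polynomials $f$ that occur in the second case.
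\end{proof}

\pa\label{setup} Let $(x,p)\in\widetilde K$, and let $f_1,\dots,f_m$ define $\widetilde K$ near this point. Choose a neighbourhood $V$ of $x$ on which each $f=f_j$ is a uniform limit of rational functions $r_\nu$ without poles, and apply Lemma \ref{tube}. Let $B$ be the normalization of $\Lambda[g_1,\dots,g_r]$. It is finite over that ring, and $B[1/t]=\Lambda[T][1/(tq)]$.

\subsection{The Non-Archimedean Part}

Sending $x$ to the seminorm $\sum a_it^i\mapsto\max_i|a_i(x)|2^{-i}$ defines a continuous section of $\widetilde K^{\na}\to K^{\na}$. By Lemma \ref{tame}(ii), it suffices to show that $\widetilde K^{\na}$ is tame.

Take $x$ non-Archimedean in (\ref{setup}), and let $\widehat B$ be the $t$-adic completion of $B$. With the $t$-adic norm for which $\|t\|=1/2$, the ring $\widehat B[1/t]$ is a Banach ring. Its spectrum is $W=\M(B,|\cdot|_0)\cap\{|t|=1/2\}$, which lies in $V$. The denominators of the $r_\nu$ do not vanish on $W$, so they are invertible in $\widehat B[1/t]$ \cite[Corollary 1.2.4]{Ber90}.

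An element of $\widehat B[1/t]$ that is bounded by $2^{-i}$ on $W$ lies in $t^i\widehat B$. Indeed, modulo $t^i\widehat B$ we may assume that it lies in $B[1/t]$. The claim then follows from the normality of $B$, because every prime divisor of $t$ defines a point of $W$. Hence the $r_\nu$ converge to an element $\widehat f\in\widehat B[1/t]$, and $|\widehat f|=|f|$ on $W$.

Let $B'=B\otimes_{\Lambda[y]}\Lambda[[y]]$, where $y_i\mapsto g_i$. This ring is finite over $\Lambda[[y]]$, and it receives a map from $\widehat B$. By Lemma \ref{completion}, the set $\Omega=W\cap\{\max_i|g_i|<1\}$ is identified with $\{|t|=1/2\}\subseteq(\Spec B')^\circ$. It is an open neighbourhood of $x$ in the non-Archimedean part of the slice $\{|t|=1/2\}$. On it, the $|f_j|$ and the absolute values of all polynomials are absolute values of elements of $B'[1/t]$.

Now cover $\widetilde K^{\na}$ by its intersections with finitely many small boxes, each intersection lying in some $\Omega\times\R^l$. These pieces, and all their intersections, are compact semialgebraic sets for schemes $\Spec B'$. They are tame by Theorem \ref{formal}, so $\widetilde K^{\na}$ is tame.

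\subsection{The Archimedean Part}

\pa Fix an Archimedean branch $\sigma$. The points of $\A^{n,\An}_{\cA}$ above it with $s>0$ are the seminorms $\ev(z,s)\colon f\mapsto|f(z)|_\infty^s$, for $z\in\C^n$. The map $\ev$ on $\C^n\times(0,1]$ is a homeomorphism onto its image if $\sigma$ is not real, and is the quotient by conjugation otherwise. \emph{Definable} will refer to the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. For an earlier use of o-minimality in such degenerations, see \cite{Ale}.

\begin{lemma}\label{definable}
The set $\{(z,s,p)\colon(\ev(z,s),p)\in K\}$ is definable.
\end{lemma}

\begin{proof}
It is a projection of the corresponding set for $\widetilde K$. Boxes give definable sets. By compactness, it suffices to show that the functions $|f(\ev(z,s))|$, for $f=f_j$, are definable on the slice $\{|t|=1/2\}$ near each point $(x,p)$ of $\widetilde K^\sigma$. If $x$ is Archimedean, then near $x$ this function is $|\tilde f(z)|_\infty^s$ with $\tilde f$ holomorphic, and the claim is clear.

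Let $x$ lie in the central fibre, and use the notation of (\ref{setup}). The complex points of $\Spec B$ with respect to $\sigma$ form a normal affine variety $Y$, and $g\colon Y\to\C^r$ is finite. Put $\Omega=\{z\in Y\colon\max_i|g_i(z)|_\infty<1/2\}$. If $z\in\Omega$ and $t(z)\ne0$, there is a unique $s\in(0,1)$ with $|t(z)|_\infty^s=1/2$, and then $\ev(z,s)\in V$. Hence a bound $|r_\nu-r_\mu|\le\eta\le1$ on $V$ gives
$$
|r_\nu(z)-r_\mu(z)|_\infty\le\eta^{1/s}\le\eta .
$$
So the $r_\nu$ converge uniformly on $\Omega\setminus\{t=0\}$ to a holomorphic function $\tilde f$. For large $\nu$, the difference $\tilde f-r_\nu$ is bounded, so it extends holomorphically to $\Omega$ by normality. It is therefore definable on the compact set $\{\max_i|g_i|_\infty\le1/4\}$, and so is $\tilde f$ away from $\{t=0\}$.

Choose $\rho<1$ with $\max_i|g_i(x)|<\rho$, and $s_0>0$ with $\rho^{1/s_0}\le1/4$. If $\ev(z,s)$ lies in the neighbourhood $\{\max_i|g_i|<\rho,\ s<s_0\}$ of $x$ in the slice, then $z$ lies in this compact set, and $|f(\ev(z,s))|=|\tilde f(z)|_\infty^s$.
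\end{proof}

\begin{proof}[End of the proof of Theorem \ref{semian}]
The quotient of $\C^n$ by conjugation embeds in a Euclidean space by invariant polynomials. So $K^\sigma\setminus K^{\triv}$ is homeomorphic to a definable set, on which $s$ and $\phi$ are definable functions. In particular, $K^\sigma$ has finite dimension. It is metrizable because $\Lambda$ is countable.

By definable triviality \cite[Chapter 9]{vdD}, there is $s_0>0$ such that $K^\sigma$ is a product above $(0,s_0]$. Thus $K^\sigma\cap\{s\le s_0\}$ deformation retracts onto $K^\sigma\cap\{s\le s'\}$ for every $s'\in(0,s_0]$. By Lemma \ref{shape}(iii), it has the shape of the ENR $K^{\triv}$. The sets $K^\sigma\cap\{s\ge s_0\}$ and $K^\sigma\cap\{s=s_0\}$ are compact and definable, hence finite polyhedra. So $K^\sigma$ has finite shape. This applies to every compact semianalytic $K$, so all the sets $K^\sigma$ are ENRs by Proposition \ref{criterion}.

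Finally, for small $\eps$, the ENR $(K^\sigma)^\eps$ contains the contractible ENR $(K^{\triv})^\eps$. By definable triviality for $\phi$, the quotient has the form $(W\times(0,\eps])^+$, which is contractible. So $(K^\sigma)^\eps$ is contractible, and $K^\sigma$ is tame.
\end{proof}

\section{Contractible neighbourhoods and global retractions}

\subsection{Extending Contractible Neighbourhoods}\label{extension}

\pa Let $X$ be the zero set of finitely many analytic functions on an open set $U\subseteq\A^{n,\An}_{\cA}$. Call a subset of $X$ \emph{global} if it has the form $\{x\in X\colon(|f_1(x)|,\dots,|f_m(x)|)\in P\}$, with the $f_j$ analytic on all of $U$ and $P$ closed semialgebraic. Global sets are stable under finite unions and intersections. Every compact subset of $X$ has a basis of compact global neighbourhoods.

\begin{lemma}\label{extend}
Let $Z\subseteq X$ be a global subset, or let $Z=X^{\triv}$. If $x\in Z$ has a basis of contractible open neighbourhoods in $Z$, then it has one in $X$.
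\end{lemma}

\begin{proof}
There are arbitrarily small open neighbourhoods $O$ of $x$ in $X$ such that $O\cap Z$ is contractible. Fix one. Call a compact global set $C\subseteq O$ \emph{thin} if $(C\setminus Z)^+$ is contractible. The empty set is thin. By Theorem \ref{semian}, all the one-point compactifications below are ENRs, so the inclusions between them are cofibrations.

\smallskip\noindent\emph{Claim 1. A nonempty thin set $C$ has a thin neighbourhood.} Choose a compact global neighbourhood $L\subseteq O$ of $C$. With $C$ defined by $f$ and $P$, let $\phi$ be the distance from $|f|$ to $P$. The graph of $\phi$ over $L$ is semianalytic, so $(L,\phi)$ and $(L\cap Z,\phi)$ are tame. Put $C'=L\cap\{\phi\le\eps\}$ for small $\eps$. Then $(C'\setminus C)^+$ and $((C'\setminus C)\cap Z)^+$ are contractible, and hence so is their quotient $(C'\setminus(C\cup Z))^+$. This is also the quotient of $(C'\setminus Z)^+$ by the contractible space $(C\setminus Z)^+$. So $C'$ is thin.

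\smallskip\noindent\emph{Claim 2. If $C$ is thin and $D\subseteq O\cap Z$ is compact, then $C\cup D$ lies in a thin set.} Choose a compact global set $L\subseteq O$ containing $D$. If $Z$ is global, take $C\cup(L\cap Z)$.

Otherwise $\cA=\O_F$ and $Z=X^{\triv}$. The ENR $Q=((C\cup L)\setminus Z)^+$ is a union of pieces indexed by the places of $F$, which meet only at infinity. Any union of pieces is a retract of $Q$, and any neighbourhood of infinity contains almost all of them. Some such neighbourhood is contractible in $Q$. Hence, for a sufficiently divisible integer $M\ge2$, the union $Q_M$ of the pieces at the finite places prime to $M$ is contractible. Take $C'=C\cup(L\cap\{|M|=1\})$. Then $(C'\setminus Z)^+$ is the wedge of $Q_M$ and a retract of $(C\setminus Z)^+$, so $C'$ is thin.

\smallskip
Using the two claims, choose thin sets $C_1\subseteq C_2\subseteq\cdots$ such that $x\in C_1$, each $C_{i+1}$ is a neighbourhood of $C_i$, and $C_{i+1}$ contains the track of a contraction of $C_i\cap Z$ in $O\cap Z$. By homotopy extension, the inclusion $C_i\to C_{i+1}$ factors up to homotopy through the contractible space $C_i/(C_i\cap Z)$. So the open set $\bigcup_iC_i\subseteq O$ is weakly contractible. It is metrizable and locally an ENR, hence contractible.
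\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

By Theorem \ref{semian}, the intersections of a local model with small boxes are compact ENRs. This gives the second half of (1), and (2) follows from the facts recalled in \S2.2.

It remains to find contractible open neighbourhoods of a point $x$. If $x$ is Archimedean, then near $x$ the space $X$ is the product of an interval with a complex analytic set, possibly taken modulo conjugation. It is therefore locally triangulable.

Suppose that $b=\lambda(x)$ is non-Archimedean. The fibre $X_b$ is a Berkovich space without boundary over the perfect field $k=\H(b)$. Near $x$, generators of the maximal ideal of $\O_{X_b,x}$ define a closed analytic subspace $Z$ of $X_b$ whose local ring at $x$ is a field. Thus $Z$ is regular at $x$. As $k$ is perfect and $Z$ has no boundary, it is smooth at $x$ \cite[\S2.6, 5.3.5, 5.4.8]{Duc}. By \cite[Theorem 3.4.1]{Ber93} and Krasner's lemma, a smooth germ is a germ of an algebraic variety. So $x$ has a basis of contractible open neighbourhoods in $Z$, by \cite[Theorem 14.4.1]{HL} and its proof.

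If $k$ is trivially valued, then it is countable. Apply Lemma \ref{extend} over $k$ to $Z\subseteq X_b$, and then over $\cA$ to $X_b\subseteq X$. The second application is legitimate because $X_b$ either equals $X^{\triv}$ or is defined near $x$ by the vanishing of a prime number.

Otherwise $k$ is a $p$-adic completion of $F$. Near $x$, the equations of $Z$ are uniform limits of rational functions with coefficients in $F$, on an open subset $V$ of the fibre of affine space. The same sequences converge uniformly on the set of powers $\{z^u\colon z\in V,\ 1/2<u<2\}$, which is open in $\A^{n,\An}_{\cA}$. So these equations extend to analytic functions over $\cA$. Together with the condition $|p|=|p(x)|$, they exhibit $Z$ as a global subset of a neighbourhood of $x$ in $X$, and Lemma \ref{extend} applies. \qed

\subsection{Proof of Theorem \ref{thmB}}

By Theorem \ref{semian}, the spaces $X^{\triv}$, $X^{\na}$ and $X^\sigma$ are compact ENRs. We use the flow $x\mapsto x^u$ that raises a seminorm to a power, as in \cite{Poi}. Let $f$ be analytic near an Archimedean point $x$. Passing to the limit from rational functions gives $|f(z^u)|=|f(z)|^u$ for $(z,u)$ near $(x,1)$ with $u\,s(z)\le1$. So the flow locally preserves the local models of $X$, and it commutes with the gluing maps. It therefore defines a local flow on $X^\sigma\cap\{s>0\}$, with $s(z^u)=u\,s(z)$. As $s$ is proper, the flow trivializes $X^\sigma$ above $(0,1]$.

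Hence $X^\sigma$ strongly deformation retracts onto $\{s\le s'\}$ for every $s'>0$. Since $X^{\triv}\hookrightarrow X^\sigma$ is a cofibration, some neighbourhood of $X^{\triv}$ deforms into $X^{\triv}$, relative to $X^{\triv}$. This neighbourhood contains $\{s\le s'\}$ for small $s'$. So $X^{\triv}$ is a strong deformation retract of $X^\sigma$. This proves (1). In case (2), it shows that $X^{\na}$ is a strong deformation retract of $X$.

For $M\ge2$, put $X_M=X\cap\{|M|=1\}$. These compact sets decrease to $X^{\triv}$ as $M$ becomes more divisible. Choose a neighbourhood $O$ of $X^{\triv}$ in $X^{\na}$ with a retraction $r\colon O\to X^{\triv}$. For sufficiently divisible $M$, the set $X_M$ deforms into $X^{\triv}$ inside $O$, relative to $X^{\triv}$. Compose this deformation with the map $O\to X_M$ that is the identity on $X_M$ and is $r$ above the branches of the primes dividing $M$. This gives a strong deformation retraction of $X_M$ onto $X^{\triv}$. Extending it by the identity above those finitely many branches proves (2). \qed

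\subsection{Proof of Theorem \ref{thmD}}

Let $k$ be the hybrid field or the residue field. We may assume that it is uncountable. In the first case, $K$ is a finite union of sets \eqref{standard} inside boxes, and the functions involved are limits of sequences of rational functions. In the second case, $K$ is defined by finitely many power series over $k$ or over the Witt ring $W(k)$; when $W(k)$ is used, all subfields below are taken to be perfect.

In both cases, the data are defined over a countable subfield $k_0$. Since extension of scalars is surjective on affine spaces, the same data define a compact set $K_L$ for every field $k_0\subseteq L\subseteq k$, and $L\mapsto K_L$ turns filtered unions into inverse limits. If $L$ is countable, then $K_L$ is an ENR, by Theorem \ref{semian} or Theorem \ref{thmC}.

A map from a cofiltered limit of compact Hausdorff spaces to an ENR factors up to homotopy through some stage. Apply this to the identity of $K_L$, for $L$ countable. We obtain a finite subset of $L$, generating a field $L'$ over $k_0$, such that the projection $i_L\colon K_L\to K_{L'}$ has a left homotopy inverse $r_L$.

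The countable fields $L$ form a closed unbounded family of countable subsets of $k$. By the pressing-down lemma \cite[Theorem 8.24]{Jech}, the field $L'$ is constant on a stationary subfamily. The compact ENR $K_{L'}$ has only countably many homotopy classes of self-maps. So we may assume that the class of $i_Lr_L$ is also constant on this subfamily.

For $L_1\subseteq L_2$ in the subfamily, the projection $K_{L_2}\to K_{L_1}$ is homotopic to $r_{L_1}i_{L_2}$, and it has the homotopy inverse $r_{L_2}i_{L_1}$. A stationary family is cofinal. Thus $K$ is an inverse limit of compact ENRs along homotopy equivalences, and $K\to K_{L_1}$ induces a bijection on homotopy classes of maps into every CW complex. Finally, $K_{L_1}$ is homotopy equivalent to a finite complex. \qed

\begin{thebibliography}{Stacks}
\bibitem[Ale]{Ale} D. Alessandrini, \emph{Logarithmic limit sets of real semi-algebraic sets}, Adv. Geom. 13 (2013).
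\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[Ber93]{Ber93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[Ber99]{Ber99} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).
\bibitem[Ber09]{Ber09} V. Berkovich, \emph{A non-Archimedean interpretation of the weight zero subspaces of limit mixed Hodge structures}, Progr. Math. 269 (2009).
\bibitem[Bor]{Bor} K. Borsuk, \emph{Theory of retracts}, PWN, 1967.
\bibitem[Bre]{Bre} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).
\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.
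\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).
\bibitem[Duc]{Duc} A. Ducros, \emph{Families of Berkovich spaces}, Ast\'erisque 400 (2018).
\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$}, Publ. Math. IH\'ES 28 (1966).
\bibitem[Elk]{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'ENS 6 (1973).
\bibitem[Epp]{Epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).
\bibitem[Fan]{Fan} L. Fantini, \emph{Normalized Berkovich spaces and surface singularities}, arXiv:1412.4676.
\bibitem[Flo51]{Flo51} E. E. Floyd, \emph{Some retraction properties of the orbit decomposition spaces of periodic maps}, Amer. J. Math. 73 (1951).
\bibitem[Flo55]{Flo55} E. E. Floyd, \emph{Orbit spaces of finite transformation groups. II}, Duke Math. J. 22 (1955).
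\bibitem[HL]{HL} E. Hrushovski and F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, 2016.
\bibitem[HTT]{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, 2009.
\bibitem[Hu]{Hu} S.-T. Hu, \emph{Theory of retracts}, Wayne State Univ. Press, 1965.
\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem[Jech]{Jech} T. Jech, \emph{Set theory}, third edition, Springer, 2003.
\bibitem[KS]{KS} K. Kurano and K. Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. 61 (2021).
\bibitem[LP]{LP} T. Lemanissier and J. Poineau, \emph{Espaces de Berkovich globaux: cat\'egorie, topologie, cohomologie}, Birkh\"auser, 2024; arXiv:2010.08858.
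\bibitem[LS]{LS} T. Lemanissier and M. Stevenson, \emph{Topology of hybrid analytifications}, arXiv:1903.01926.
\bibitem[Poi]{Poi} J. Poineau, \emph{La droite de Berkovich sur $\Z$}, Ast\'erisque 334 (2010).
\bibitem[PT]{PT} J. Poineau and D. Turchetti, \emph{Schottky spaces and universal Mumford curves over $\Z$}, Selecta Math. 28 (2022).
\bibitem[Stacks]{Stacks} \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem[Tem]{Tem} M. Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010).
\bibitem[Thu]{Thu} A. Thuillier, \emph{G\'eom\'etrie toro\"idale et g\'eom\'etrie analytique non archim\'edienne}, Manuscripta Math. 123 (2007).
\bibitem[West]{West} J. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977).
\bibitem[Why]{Why} G. T. Whyburn, \emph{Analytic topology}, Amer. Math. Soc., 1942.
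\end{thebibliography}

\end{document}
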